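\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\As}{\mathscr{A}}
\newcommand{\Bs}{\mathscr{B}}
\newcommand{\Cs}{\mathscr{C}}
\newcommand{\Fs}{\mathscr{F}}
\newcommand{\Hs}{\mathscr{H}}
\newcommand{\Ls}{\mathscr{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Max}{Max}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[The local maximum principle for Banach rings]{On the local maximum principle for Banach rings and the locality of plurisubharmonicity}
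\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\As$ be an arbitrary commutative Banach ring. We prove that analytic and plurisubharmonic functions on its Berkovich spectrum satisfy the local maximum principle away from the Shilov boundary. We deduce that a metric on an ample line bundle over a projective $\As$-scheme is a limit of Fubini--Study metrics as soon as it is plurisubharmonic near each point.
\end{abstract}

\maketitle

This text is concerned with the passage from local to global for plurisubharmonic functions on Berkovich spaces. We work over an arbitrary commutative Banach ring, as in the first chapter of~\cite{Ber90}. This covers non-archimedean fields and Banach algebras over them, hybrid rings, and the ring of integers.

There are two ways of defining plurisubharmonicity on these spaces. The global one goes back to S.~Zhang~\cite{Zha95}: a metric on an ample line bundle is required to be a limit of metrics defined by global sections. It was developed by S.~Boucksom, D.~Eriksson, C.~Favre and M.~Jonsson~\cite{BFJ16,BE21,BJ22}, and carried over to Banach rings by L.~Pille-Schneider~\cite{PS23}. The local one is due to A.~Thuillier~\cite{Thu05} for curves and to A.~Chambert-Loir and A.~Ducros~\cite{CLD12} in any dimension; their Monge--Amp\`ere operator is defined for functions that are locally uniform limits of smooth plurisubharmonic functions. The global condition implies the local one, and the problem is whether the converse holds. Over a non-archimedean field it does for piecewise linear metrics, by the work of W.~Gubler, K.~K\"unnemann and F.~Martin~\cite{GK19,GM19}. For general metrics, to our knowledge, it was not even known that the global condition is of a local nature.

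We answer this question by means of a maximum principle. Let $\As$ be a commutative Banach ring. Its spectrum $\Mc(\As)$ has a smallest closed subset $\Gamma(\As)$ on which every element of $\As$ reaches its maximal absolute value, the Shilov boundary. We call an upper semicontinuous function \emph{plurisubharmonic} (psh) if, at each point, it satisfies the sub-mean value inequality for the Jensen measures carried by some neighbourhood of this point (Definition~\ref{def:psh}). This is a weak local condition. It is satisfied by $\log|f|$ for $f$ analytic, and we shall see that it is satisfied by the local limits considered in~\cite{CLD12}.

\begin{thmintro}\label{thm:max}
Let $K$ be a non-empty compact subset of $\Mc(\As)$, with topological boundary $\partial K$. Let $u$ be a psh function on a neighbourhood of $K$. Then the maximum of $u$ on $K$ is reached at a point of $\partial K\cup(K\cap\Gamma(\As))$.
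\end{thmintro}

We write metrics additively. A \emph{Fubini--Study metric} on a line bundle $L$ over a projective $\As$-scheme $X$ is a metric of the form
\[\frac1m\max_{i}\,(\log|s_i|+\lambda_i),\]
where $m\ge1$, the $s_i$ are finitely many global sections of $L^{\otimes m}$ without common zero on $X^\an$, and the $\lambda_i$ are real numbers.

\begin{thmintro}\label{thm:global}
Let $X$ be a projective $\As$-scheme and $L$ an ample line bundle on $X$. An upper semicontinuous metric on $L$ has psh local weights if and only if it is the limit of a decreasing net of Fubini--Study metrics. If the metric is moreover continuous, it is then a uniform limit of Fubini--Study metrics.
\end{thmintro}

No assumption is made on the singularities of $X$ or on the residue characteristics. For continuous functions, the condition can be tested on much more general coverings than open ones, for instance on an alteration or on the strata of a stratification.

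\begin{thmintro}\label{thm:descent}
Assume that $\As$ is noetherian. Let $\pi\colon X'\to X$ be a surjective morphism of separated $\As$-schemes of finite type. Let $u$ be a continuous real function on an open subset of $X^\an$. If $u\circ\pi$ is psh, then $u$ is psh.
\end{thmintro}

For a complex Banach algebra and $u=\log|f|$, Theorem~\ref{thm:max} is the local maximum modulus principle of H.~Rossi~\cite{Ros60}, whose proof rests on the solution of Cousin problems in several complex variables. T.~Gamelin and N.~Sibony~\cite{GS80} defined subharmonicity for complex uniform algebras through Jensen measures and proved a localization theorem for it. We follow their scheme in Sections~3 and~4, where we also use classical arguments of E.~Bishop~\cite{Bis63}, H.~Bauer~\cite{Bau61} and H.~Bremermann~\cite{Bre56}.

On the non-archimedean side, V.~Berkovich proved the local maximum modulus principle for affinoid algebras~\cite[Proposition~2.5.20]{Ber90}. W.~Gubler and J.~Rabinoff~\cite[Section~6]{GR25} obtained local and global maximum principles for functions on analytic spaces that are subharmonic along curves. These results concern spaces of finite type. The proof of Theorem~\ref{thm:global} requires more, even for a variety over a field, because the principle has to be applied to a polynomial hull, whose algebra has no finiteness property in general.

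Our proof uses only the basic properties of the spectrum. Its starting point is the splitting of a Laurent series into its positive and negative parts, as in J.~Tate's acyclicity theorem~\cite{Tat71}. That this argument remains useful outside the affinoid setting is known from the work of F.~Bambozzi and K.~Kremnizer~\cite{BK24} and of D.~Clausen and P.~Scholze~\cite{CS22}. We need an approximate form of it, which holds for every Banach ring and requires no structure sheaf.

\medbreak

The article is organized as follows. In the first section, we show that cutting the spectrum by an inequality $|g|\le r$ or $|g|\ge r$ creates new boundary points only where $|g|=r$. In the second, we move the maximum of a function into a small domain defined by such inequalities, which gives Theorem~\ref{thm:max} for analytic functions. The third section introduces psh functions and completes the proof of Theorem~\ref{thm:max}. In the fourth, we apply it to the polynomial hull of a disc bundle and obtain Theorem~\ref{thm:global}, together with the comparison with~\cite{CLD12}. The last section is devoted to Theorem~\ref{thm:descent}.

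\section{Boundaries of Laurent domains}

Let $(\As,\|\cdot\|)$ be a commutative Banach ring. Its norm is submultiplicative and is not assumed to be ultrametric. The spectrum $\Mc(\As)$ is the set of multiplicative seminorms bounded by $\|\cdot\|$. A point $x$ has a completed residue field $\Hs(x)$, and we write $a(x)$ for the image of $a\in\As$ in it. We shall use three facts from~\cite[Theorem~1.2.1, Corollary~1.2.4 and Theorem~1.3.1]{Ber90}:
\begin{itemize}
\item the space $\Mc(\As)$ is compact and Hausdorff;
\item an element of $\As$ without zero on $\Mc(\As)$ is invertible;
\item for every $a\in\As$, we have $\lim_n\|a^n\|^{1/n}=\max_{\Mc(\As)}|a|$.
\end{itemize}
The maximum of a non-negative function on the empty set is taken to be $0$.

\begin{defi}
A \emph{boundary} of $\As$ is a closed subset $\Gamma$ of $\Mc(\As)$ such that $\max_\Gamma|a|=\max_{\Mc(\As)}|a|$ for every $a\in\As$.
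\end{defi}

Fix $g\in\As$ and $r>0$. Let $\Ls$ be the Banach ring of series $\sum_{i\in\Z}a_iT^i$ with coefficients in $\As$ whose norm $\sum_i\|a_i\|r^i$ is finite. Let $\Ls_+$ (resp.~$\Ls_-$) be the closed subring of series involving only exponents $i\ge0$ (resp.~$i\le0$). Set
\[\As_+=\Ls_+/\overline{(T-g)},\qquad \As_-=\Ls_-/\overline{(1-gT^{-1})},\qquad \As_0=\Ls/\overline{(T-g)},\]
with the quotient norms. There are natural morphisms $\As_\pm\to\As_0$.

The ring $\As$ has dense image in $\As_+$, and $\As[1/g]$ has dense image in $\As_-$ and in $\As_0$. If $|g(x)|\le r$, then $T\mapsto g(x)$ defines a contracting morphism $\Ls_+\to\Hs(x)$ that factors through $\As_+$, and similarly in the two other cases. The spectra of $\As_+$, $\As_-$ and $\As_0$ are thus identified with the subsets
\[M_+=\{|g|\le r\},\qquad M_-=\{|g|\ge r\},\qquad M_0=\{|g|=r\}\]
of $\Mc(\As)$, with the same completed residue fields.

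\begin{lem}\label{lem:gluing}
Let $b_+\in\As_+$, $b_-\in\As_-$ and $\eps>0$. Assume that $b_+-b_-$ has norm less than $\eps$ in $\As_0$. Then there exists $a\in\As$ such that $|a-b_+|\le\eps$ on $M_+$ and $|a-b_-|\le\eps$ on $M_-$.
\end{lem}
\begin{proof}
Lift $b_\pm$ to $B_\pm\in\Ls_\pm$. Since the inequality in the assumption is strict, we may write
\[B_+-B_-=(T-g)H+E\]
with $H,E\in\Ls$ and $\|E\|<\eps$. Write $H=H_++H_-$ and $E=E_++E_-$, where the index $+$ collects the exponents $i\ge0$ and the index $-$ the exponents $i<0$. Then
\[B_+-(T-g)H_+-E_+=B_-+(1-gT^{-1})\,TH_-+E_-.\]
The left-hand side belongs to $\Ls_+$ and the right-hand side to $\Ls_-$, so both are equal to an element $a$ of $\As$. At a point $x$ of $M_+$, evaluating the left-hand side at $T=g(x)$ gives $|a(x)-b_+(x)|\le\|E_+\|\le\eps$. At a point of $M_-$, evaluate the right-hand side instead.
\end{proof}

\begin{prop}\label{prop:cut}
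Let $\Gamma$ be a boundary of $\As$. Then $(\Gamma\cap M_+)\cup M_0$ is a boundary of $\As_+$, and $(\Gamma\cap M_-)\cup M_0$ is a boundary of $\As_-$.
\end{prop}
\begin{proof}
Let $b\in\As_+$ and let $\sigma$ be a real number greater than the maximum of $|b|$ on $(\Gamma\cap M_+)\cup M_0$. By the spectral radius formula in $\As_0$, the norm of $b^n$ in $\As_0$ is less than $\sigma^n$ for $n$ large. Lemma~\ref{lem:gluing}, applied to $b^n$ and $0$, provides $a\in\As$ such that $|a-b^n|\le\sigma^n$ on $M_+$ and $|a|\le\sigma^n$ on $M_-$.

We have $|a|\le2\sigma^n$ on $\Gamma$, hence on $\Mc(\As)$. It follows that $|b|^n\le3\sigma^n$ on $M_+$. Letting $n$ go to infinity, we find $|b|\le\sigma$ on $M_+$. The proof for $\As_-$ is the same, with the signs exchanged.
\end{proof}

A \emph{Laurent domain} is a subset $W$ of $\Mc(\As)$ given by finitely many inequalities of the form $|g|\le r$ or $|g|\ge r$, with $g\in\As$ and $r>0$. We keep these inequalities as part of the data, and denote by $W^\circ$ the open set where all of them are strict. Every neighbourhood of a point $x$ contains a Laurent domain $W$ with $x\in W^\circ$. Iterating the construction above, we obtain a Banach $\As$-algebra $\As_W$ with spectrum $W$, and Proposition~\ref{prop:cut} gives the following statement by induction.

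\begin{cor}\label{cor:laurent}
Let $\Gamma$ be a boundary of $\As$ and $W$ a Laurent domain. Then $(\Gamma\cap W)\cup(W\setminus W^\circ)$ is a boundary of $\As_W$. \qed
\end{cor}

\section{Maxima of analytic functions}

Let $\As$ be a commutative Banach ring. If $h$ is a continuous non-negative function on a compact space $V$ and is not identically zero, we denote by $\Max(h,V)$ the set where it reaches its maximum. The use of this notation includes the assertion that $h$ is not identically zero on $V$.

We first show that such a set can be made small.

\begin{lem}\label{lem:peak}
Let $V$ be a compact subset of $\Mc(\As)$ and $h\colon V\to\R_+$ a continuous function that is not identically zero. Let $(U_i)$ be a family of open subsets of $\Mc(\As)$ covering $\Max(h,V)$. Then there exist $N\ge1$ and $a\in\As$ such that $\Max(h^N|a|,V)$ is contained in one of the $U_i$.
\end{lem}
\begin{proof}
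We start with an observation. Let $h_1,h_2$ be continuous non-negative functions on a compact space $S$, set $S_1=\Max(h_1,S)$, and let $U$ be an open set containing $\Max(h_2,S_1)$. Then
\begin{equation}\label{eq:peak}
\Max(h_1^Nh_2,S)\subset U\quad\text{for $N$ large.}
\end{equation}
Indeed, we may assume that $\max_Sh_1=\max_{S_1}h_2=1$, so that $h_1^Nh_2$ takes the value $1$. The compact set $\{h_2\ge1\}\setminus U$ does not meet $S_1$, so $h_1^Nh_2<1$ on it for $N$ large. On the rest of $S\setminus U$, we have $h_1^Nh_2\le h_2<1$.

Set $Z=\Max(h,V)$. Cover $Z$ by finitely many sets $W^\circ$, each contained in some $U_i$, and let $g_1,\dots,g_n$ be all the elements of $\As$ that occur in their definitions. Put $Z_0=Z$ and let $Z_j$ be the set of points of $Z_{j-1}$ where $|g_j|$ is maximal. All the $|g_j|$ are constant on $Z_n$, so $Z_n$ is contained in one of the $U_i$, say $U$.

We claim that, for each $j$, there is $a_j\in\As$ with $\Max(|a_j|,Z_j)\subset U$. Take $a_n=1$ and proceed by descending induction. If $g_j$ vanishes identically on $Z_{j-1}$, then $Z_{j-1}=Z_j$ and we take $a_{j-1}=a_j$. Otherwise, \eqref{eq:peak} allows us to take $a_{j-1}=g_j^Na_j$ with $N$ large. A last application of~\eqref{eq:peak}, to $h$ and $|a_0|$ on $V$, proves the lemma.
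\end{proof}

The next result is known in various degrees of generality (see~\cite{Bau61,EM02}). We include it since it follows at once from the lemma.

\begin{prop}\label{prop:shilov}
Let $\Gamma(\As)$ be the set of points of $\Mc(\As)$ all of whose neighbourhoods contain a set of the form $\Max(|a|,\Mc(\As))$ with $a\in\As$. Then $\Gamma(\As)$ is the smallest boundary of $\As$.
\end{prop}
\begin{proof}
The set $\Gamma(\As)$ is closed. A boundary is closed and meets every set $\Max(|a|,\Mc(\As))$, hence contains $\Gamma(\As)$. If some $\Max(|a|,\Mc(\As))$ did not meet $\Gamma(\As)$, it would be covered by open sets containing no set of this form, contrary to Lemma~\ref{lem:peak}.
\end{proof}

Following~\cite[Section~1.5]{Ber90}, an \emph{analytic function} on an open subset $\Omega$ of $\Mc(\As)$ is a family $(f(x)\in\Hs(x))_{x\in\Omega}$ that is locally a uniform limit of fractions $a/b$, with $a,b\in\As$ and $b$ without zero on the neighbourhood considered. The function $|f|$ is then continuous. Products of analytic functions are analytic, and so are the inverses of those without zero.

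\begin{thm}\label{thm:rossi}
Let $V$ be a compact subset of $\Mc(\As)$ and $f$ an analytic function on a neighbourhood of $V$. Then
\[\max_V|f|=\max_{\partial V\cup(V\cap\Gamma(\As))}|f|.\]
\end{thm}
\begin{proof}
Assume that the equality fails. Then $\Max(|f|,V)$ is contained in the open set $\Omega=V\setminus(\partial V\cup\Gamma(\As))$. Cover it by sets $W^\circ$, where $W$ is a Laurent domain contained in $\Omega$ on which $f$ is a uniform limit of fractions. By Lemma~\ref{lem:peak}, there are one such $W$ and a function $f'=f^Nc$, with $c\in\As$, such that $\Max(|f'|,V)\subset W^\circ$. In particular,
\[\max_W|f'|>\max_{W\setminus W^\circ}|f'|.\]
By uniform approximation, the same inequality holds for a fraction $a/b$ whose denominator has no zero on $W$. The element $b$ is invertible in $\As_W$, so $a/b$ belongs to $\As_W$. Since $W$ does not meet $\Gamma(\As)$, this contradicts Corollary~\ref{cor:laurent}.
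\end{proof}

In particular, the Shilov boundary is determined locally.

\begin{cor}
A point of $\Mc(\As)$ lies outside $\Gamma(\As)$ if and only if it has a neighbourhood $\Omega$ such that $\max_V|f|=\max_{\partial V}|f|$ for every compact subset $V$ of $\Omega$ and every function $f$ analytic near $V$.
\end{cor}
\begin{proof}
The condition is necessary by Theorem~\ref{thm:rossi}, and sufficient by the description of $\Gamma(\As)$ in Proposition~\ref{prop:shilov}.
\end{proof}

For affinoid algebras, the following consequence is due to J.~Poineau~\cite[Corollaire~1.3]{Poi14}.

\begin{cor}
Let $f,g\in\As$ and $r>0$. Every connected component of $E=\{|f|\le r|g|\}$ contains a zero of $f$ or a point of $\Gamma(\As)$.
\end{cor}
\begin{proof}
Let $F$ be the union of $\Gamma(\As)$ and the zero set of $f$. Since $E$ is compact, a component that does not meet $F$ is contained in an open and closed subset $D$ of $E$ that does not meet $F$. Choose a compact neighbourhood $V$ of $D$, disjoint from $F$, with $V\cap E=D$. The function $g/f$ is analytic near $V$. Its absolute value is at least $1/r$ on $D$ and less than $1/r$ on $\partial V$, which contradicts Theorem~\ref{thm:rossi}.
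\end{proof}

\section{Plurisubharmonic functions}

Let $\As$ be a commutative Banach ring and $X$ a separated $\As$-scheme of finite type. If $X=\Spec B$, then $X^\an$ is the set of multiplicative seminorms on $B$ that restrict to points of $\Mc(\As)$, with the topology of pointwise convergence. In general it is obtained by gluing. The space $X^\an$ is Hausdorff and locally compact, and it is compact if $X$ is projective. For $X=\Spec\As$, it is $\Mc(\As)$.

Analytic functions on open subsets of $X^\an$ are defined as before, using fractions of regular functions on an affine open subset of $X$ containing the point under consideration. The choice of this affine subset does not matter, as one sees by passing to principal open subsets.

Let $V$ be a compact subset of $X^\an$ and $x\in V$. We denote by $J(x,V)$ the set of \emph{Jensen measures} for $x$ on $V$, that is, of Radon probability measures $\mu$ on $V$ such that
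\[\log|f(x)|\le\int\log|f|\,d\mu\]
for every function $f$ analytic near $V$. If $x\in V'\subset V$, then $J(x,V')\subset J(x,V)$.

\begin{defi}\label{def:psh}
Let $\Omega$ be an open subset of $X^\an$. An upper semicontinuous function $u\colon\Omega\to\R\cup\{-\infty\}$ is \emph{psh} if every point $x$ of $\Omega$ has a compact neighbourhood $V\subset\Omega$ such that
\begin{equation}\label{eq:submean}
u(x)\le\int u\,d\mu\quad\text{for all }\mu\in J(x,V).
\end{equation}
\end{defi}

The constants and the functions $\log|f|$, with $f$ analytic, are psh. Finite sums, finite maxima and positive multiples of psh functions are psh. Note that~\eqref{eq:submean} is automatic when $u(x)=-\infty$. It also holds, for $V$ small, if there is a psh function $v$ near $x$ with $v\le u$ and $v(x)=u(x)$.

\begin{lem}\label{lem:pullback}
Let $\As\to\As'$ be a bounded morphism of Banach rings, $X'$ a separated $\As'$-scheme of finite type and $p\colon X'\to X$ a morphism of $\As$-schemes. Let $S$ be a locally closed subscheme of $X$ and $u$ a psh function on an open subset $\Omega$ of $S^\an$. If $\Omega'$ is an open subset of $X'^{\an}$ with $p(\Omega')\subset\Omega$, then $u\circ p$ is psh on $\Omega'$.
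\end{lem}
\begin{proof}
Regular functions on $S$ lift locally to $X$, so analytic functions on open subsets of $\Omega$ pull back to analytic functions on open subsets of $\Omega'$. Let $x'\in\Omega'$, and let $V$ be a neighbourhood of $x=p(x')$ as in Definition~\ref{def:psh}. Choose a compact neighbourhood $V'\subset\Omega'$ of $x'$ with $p(V')\subset V$. For $\mu\in J(x',V')$, we have $p_*\mu\in J(x,V)$, whence the result.
\end{proof}

We now return to $\Mc(\As)$. The next lemma combines Theorem~\ref{thm:rossi} with Bishop's construction of Jensen measures~\cite{Bis63}.

\begin{lem}\label{lem:jensen}
Let $V$ be a compact subset of $\Mc(\As)$ disjoint from $\Gamma(\As)$, and let $x\in V$. Then $J(x,V)$ contains a measure carried by $\partial V$.
\end{lem}
\begin{proof}
By Theorem~\ref{thm:rossi} applied to $f=1$, the set $\partial V$ is not empty. Let $Q$ be the set of continuous real functions $h$ on $\partial V$ for which there exist $m\ge1$ and a function $f$ analytic near $V$, with $f(x)\ne0$, such that
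\[h\ge\frac1m\bigl(\log|f|-\log|f(x)|\bigr)\quad\text{on }\partial V.\]
This set contains $0$ and is stable under sums and under multiplication by positive rational numbers. Its closure is therefore a convex cone. By Theorem~\ref{thm:rossi}, this closure does not meet the open convex cone of everywhere negative functions.

The Hahn--Banach theorem provides a non-zero continuous linear form that is non-negative on $Q$ and non-positive on negative functions. After normalization, it is a Radon probability measure $\mu$ on $\partial V$. If $f(x)\ne0$, the function $\max(\log|f|,-n)-\log|f(x)|$ belongs to $Q$ for every $n$. Integrating and letting $n$ go to infinity, we find that $\mu\in J(x,V)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
Let $Z$ be the non-empty compact set where $u|_K$ is maximal. Assume that $Z$ is contained in the open set $\Omega=K\setminus(\partial K\cup\Gamma(\As))$. We choose an extreme point of $Z$, following~\cite{Bau61}.

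Call a non-empty closed subset $F$ of $Z$ a \emph{face} if, for every $x\in F$, each Radon probability measure $\mu$ on $Z$ satisfying
\[\log|a(x)|\le\int\log|a|\,d\mu\quad\text{for all }a\in\As\]
has its support in $F$. The set $Z$ is a face, and so is the intersection of a totally ordered family of faces. Hence there is a minimal face. If $F$ is a face and $a\in\As$, the set of points of $F$ where $|a|$ is maximal is again a face. Every $|a|$ is thus constant on a minimal face, which is therefore reduced to a point $x$.

Choose a compact neighbourhood $V\subset\Omega$ of $x$ for which~\eqref{eq:submean} holds. By Lemma~\ref{lem:jensen}, there is $\mu\in J(x,V)$ carried by $\partial V$. Since $u\le u(x)$ on $V$ and $u(x)\le\int u\,d\mu$, the measure $\mu$ is carried by $Z$. As $\{x\}$ is a face, $\mu$ is the Dirac mass at $x$. This is absurd, since $x\notin\partial V$.
\end{proof}

\section{Global approximation}

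Let $\As$ be a commutative Banach ring, $X$ a projective $\As$-scheme and $L$ an ample line bundle on $X$. A \emph{metric} $\phi$ on $L$ assigns to each generator $s$ of $L$ over a Zariski open subset $U$ a \emph{local weight} $\phi_s\colon U^\an\to\R\cup\{-\infty\}$, compatibly with restriction and in such a way that $\phi_{as}=\phi_s-\log|a|$ for every unit $a$. A section $t$ of $L^{\otimes m}$ defines the metric $\frac1m\log|t|$, with weights $\frac1m\log|t/s^m|$. A metric is called upper semicontinuous, psh, or continuous if its weights are; continuous metrics are understood to be finite.

Replacing $L$ by a power, we may assume that $X=\Proj R$ and $L=\mathscr{O}(1)$, where $R$ is a graded quotient of $\As[T_0,\dots,T_N]$. Let $Y=\Spec R$, and let $p$ be the projection to $X$ from the complement of $\{T_0=\dots=T_N=0\}$. To a metric $\phi$ we attach the function $\hat\phi$ on $Y^\an$ given by
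\[\hat\phi(y)=\phi_{T_i}(p(y))+\log|T_i(y)|\quad\text{if }T_i(y)\ne0,\]
and by $\hat\phi(y)=-\infty$ if all the $T_i$ vanish at $y$. We may compare $\phi$ with the Fubini--Study metric $\max_i\log|T_i|$ on the compact space $X^\an$. This shows that $\hat\phi$ is upper semicontinuous when $\phi$ is. It also shows that, when $\phi$ is continuous, $e^{\hat\phi}$ is continuous and lies between two positive multiples of $\max_i|T_i|$.

Let $y\in Y^\an$ and let $t$ be an element of a complete valued extension of $\Hs(y)$. Write $F=\sum_jF_j$ for the decomposition of $F\in R$ into homogeneous components. The seminorm $F\mapsto|\sum_jF_j(y)t^j|$ is a point $t\cdot y$ of $Y^\an$, and $\hat\phi(t\cdot y)=\hat\phi(y)+\log|t|$. As the extension varies, $|t|$ takes every non-negative real value, and
\begin{equation}\label{eq:cauchy}
\max_j|F_j(y)|\le\sup_{|t|\le1}|F(t\cdot y)|.
\end{equation}
If $\Hs(y)$ is non-archimedean, both assertions are seen by using Gauss norms. Otherwise $\Hs(y)$ embeds in $\C$, endowed with a power of the usual absolute value, and~\eqref{eq:cauchy} is Cauchy's inequality.

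Let $\psi$ be a continuous metric, and consider the disc bundle $D_\psi=\{\hat\psi\le0\}$. The $T_i$ are bounded on it, so $\|F\|_\psi=\sup_{D_\psi}|F|$ is a seminorm on $R$. Let $\Cs_\psi$ be the corresponding separated completion; over a field, such algebras are studied in~\cite{Fan25}. The morphism $\As\to\Cs_\psi$ is bounded, and the spectrum of $\Cs_\psi$ is the polynomial hull
\[\widehat D_\psi=\{y\in Y^\an\mid |F(y)|\le\|F\|_\psi\text{ for all }F\in R\}.\]
By construction, the closed subset $D_\psi$ is a boundary of $\Cs_\psi$. Hence $\Gamma(\Cs_\psi)\subset D_\psi$.

The following statement is a version of Bremermann's argument with Hartogs domains~\cite{Bre56}.

\begin{prop}\label{prop:hull}
Let $\phi$ be an upper semicontinuous metric. Assume that, for every continuous metric $\psi\ge\phi$, we have $\hat\phi\le0$ on $\widehat D_\psi$. Then, for every continuous metric $\psi>\phi$, there is a Fubini--Study metric $\chi$ such that $\phi<\chi<\psi$.
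\end{prop}
\begin{proof}
Let $\psi\ge\phi$ be continuous, and let $\Fs$ be the set of Fubini--Study metrics $\chi\le\psi$. It is not empty, since it contains $\max_i\log|T_i|-c$ for $c$ large. We first show that
\begin{equation}\label{eq:envelope}
\phi\le\sup_{\chi\in\Fs}\chi.
\end{equation}
Let $x\in X^\an$ and $0<\theta<1$. By scaling, we find $y\in p^{-1}(x)$ with $\sup_{\chi\in\Fs}\hat\chi(y)=\log\theta$.

Let $F\in R$ and $M>\|F\|_\psi$. By~\eqref{eq:cauchy}, we have $|F_j|\le M$ on $D_\psi$ for all $j$. For $j\ge1$, this means by homogeneity that the metric $\frac1j(\log|F_j|-\log M)$ is at most $\psi$. Its maximum with an element of $\Fs$ belongs to $\Fs$, so $|F_j(y)|\le M\theta^j$. This inequality also holds for $j=0$, because $0\cdot y\in D_\psi$. Summing over $j$ gives
\[|F(y)|\le(1-\theta)^{-1}\|F\|_\psi.\]
Applying this to the powers of $F$, we see that $y\in\widehat D_\psi$. The assumption then yields $\hat\phi(y)\le0$, that is, $\phi\le\sup_{\chi\in\Fs}\chi-\log\theta$ at $x$. Letting $\theta$ tend to $1$ proves~\eqref{eq:envelope}.

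Now let $\psi>\phi$ be continuous. By compactness, there is $\eps>0$ with $\psi-2\eps\ge\phi$. By~\eqref{eq:envelope}, for each point $x$ there is a Fubini--Study metric $\chi_x\le\psi-2\eps$ such that $\chi_x+\eps>\phi$ at $x$, hence near $x$. Finitely many of these neighbourhoods cover $X^\an$, and we take for $\chi$ the maximum of the corresponding metrics $\chi_x+\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Let $\phi$ be a psh metric and $\psi\ge\phi$ a continuous one. The function $\hat\phi$ is psh on $\widehat D_\psi=\Mc(\Cs_\psi)$. Indeed, where $T_i\ne0$ it is a sum of two psh functions, by Lemma~\ref{lem:pullback}, and at the remaining points its value is $-\infty$. By Theorem~\ref{thm:max}, applied to the whole of $\Mc(\Cs_\psi)$, its maximum is reached on $\Gamma(\Cs_\psi)\subset D_\psi$, where $\hat\phi\le\hat\psi\le0$. Proposition~\ref{prop:hull} therefore applies to $\phi$.

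Taking for $\psi$ the minimum of two Fubini--Study metrics greater than $\phi$, we see that these metrics form a decreasing net. Its limit is $\phi$, since $\phi$ is the infimum of the continuous metrics greater than it. If $\phi$ is continuous, we obtain uniform approximation by taking $\psi=\phi+\eps$.

Conversely, the weights of a Fubini--Study metric satisfy~\eqref{eq:submean} for every compact set $V$ on which they are defined. This inequality passes to decreasing nets of upper semicontinuous functions, because the measures are Radon measures.
\end{proof}

We now show that the neighbourhood in Definition~\ref{def:psh} can be chosen independently of the function. Let $X$ be any separated $\As$-scheme of finite type. A \emph{standard compact set} of $X^\an$ is a subset
\[V=\{|g_i|\le r_i\text{ for }i\in I,\ |g_j|\ge r_j\text{ for }j\in I'\}\]
of $(\Spec B)^\an$, where $\Spec B$ is an open subset of $X$, the sets $I$ and $I'$ are finite, the radii are positive, and the $g_i$, for $i\in I$, generate the $\As$-algebra $B$. Every point has a basis of neighbourhoods of this form.

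Let $B_V$ be obtained from $B$ by inverting the $g_j$, for $j\in I'$, and let $\Bs_V$ be its separated completion for the supremum seminorm on $V$. Every point of $\Mc(\Bs_V)$ satisfies the inequalities defining $V$, so $\Mc(\Bs_V)=V$. We denote by $\Fs(V)$ the set of functions $\frac1m\max_i(\log|f_i|+\lambda_i)$, where the $f_i\in B_V$ have no common zero on $V$. They satisfy~\eqref{eq:submean} at every point $x$ of $V$. By density, every Fubini--Study metric on the trivial bundle over $\Spec\Bs_V$, seen as a function on $V$, is a uniform limit of elements of $\Fs(V)$.

\begin{cor}\label{cor:standard}
Let $V$ be a standard compact set and $u$ a psh function on a neighbourhood of $V$. For every continuous function $h>u$ on $V$, there is $\chi\in\Fs(V)$ with $u<\chi<h$. In particular, \eqref{eq:submean} holds for this set $V$ and every $x\in V$.
\end{cor}
\begin{proof}
By Lemma~\ref{lem:pullback}, $u$ is psh on $\Mc(\Bs_V)$. As in the proof of Theorem~\ref{thm:global}, Proposition~\ref{prop:hull} applies to it, over the Banach ring $\Bs_V$ and with $R=\Bs_V[T_0]$. The strict inequalities it provides survive a small uniform perturbation, whence the first assertion. For $\mu\in J(x,V)$, we then have $u(x)<\chi(x)\le\int h\,d\mu$, and it remains to take the infimum over $h$.
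\end{proof}

\begin{cor}\label{cor:limits}
Limits of decreasing nets of psh functions are psh. So are locally uniform limits of psh functions.
\end{cor}
\begin{proof}
Fix a small standard compact neighbourhood of the given point and pass to the limit in~\eqref{eq:submean}.
\end{proof}

We can now compare the two definitions recalled in the introduction. Let $k$ be a complete non-archimedean field. On the analytification of a $k$-scheme of finite type, sections of the structure sheaf are analytic functions in our sense. By a \emph{smooth psh function} we mean a smooth function $v$ whose form $d'd''v$ is positive (see~\cite{CLD12,GK19}). The only property we use is that each point has a compact neighbourhood $V$ on which
\[v=G\circ\tau,\qquad\tau=(\log|f_1|,\dots,\log|f_n|),\]
where the $f_i$ are invertible analytic functions, $\tau(V)$ is a finite union of convex polytopes, and $G$ is a smooth function on a neighbourhood of $\tau(V)$ that is convex on each of these polytopes.

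\begin{cor}
Let $X$ be a projective $k$-scheme, $L$ an ample line bundle on $X$ and $\phi$ a continuous metric on $L$. Assume that the weights of $\phi$ are, locally on $X^\an$, uniform limits of smooth psh functions. Then $\phi$ is a uniform limit of Fubini--Study metrics.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:global} and Corollary~\ref{cor:limits}, it is enough to show that a function $v=G\circ\tau$ as above is psh in the sense of Definition~\ref{def:psh}. Fix a point $x$ in the interior of $V$ and let $\ell$ be the affine function tangent to $G$ at $\tau(x)$. We have $\ell\le G$ on each polytope containing $\tau(x)$, and a small neighbourhood of $x$ is sent by $\tau$ into the union of these polytopes. Hence $\ell\circ\tau\le v$ near $x$, with equality at $x$. The function $\ell\circ\tau$ is psh, since the functions $\pm\log|f_i|$ are. Thus $v$ satisfies~\eqref{eq:submean} at $x$.
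\end{proof}

\begin{rem}
When the absolute value of $k$ is not trivial, a uniform limit of Fubini--Study metrics is the same thing as a semipositive metric in the sense of Zhang (see~\cite{BE21}).
\end{rem}

\section{Descent}

Let $\As$ be a commutative Banach ring. We prove Theorem~\ref{thm:descent} by treating finite free coverings first and stratifications next.

\begin{lem}\label{lem:finite}
Let $B$ be an $\As$-algebra of finite type and $B'$ a $B$-algebra that is free of rank $d\ge1$ as a module. Let $q\colon\Spec B'\to\Spec B$ be the associated morphism and $u$ a continuous real function on an open subset $\Omega$ of $(\Spec B)^\an$. If $u\circ q$ is psh, then $u$ is psh.
\end{lem}
\begin{proof}
Let $V\subset\Omega$ be a standard compact set defined by elements of $B$. Since $B'$ is integral over $B$, its elements are bounded on $V'=q^{-1}(V)$. Hence $V'$ is a standard compact set, with $B'_{V'}=B'\otimes_BB_V$.

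For $f$ in this ring and $x\in V$, let $\rho_f(x)$ be the maximum of $|f|$ on the non-empty finite set $q^{-1}(x)$. It is the largest absolute value of a root of the characteristic polynomial $T^d+a_1(f)T^{d-1}+\dots+a_d(f)$ at $x$, where $a_j(f)\in B_V$. The usual bounds between roots and coefficients give
\[\tfrac12\,\rho_f\le\max_j|a_j(f)|^{1/j}\le d\,\rho_f.\]
Applying them to the powers of $f$, we see that $\log\rho_f$ is the uniform limit of the functions $\max_j\frac1{nj}\log|a_j(f^n)|$. It therefore satisfies~\eqref{eq:submean} on $V$.

By Corollary~\ref{cor:standard}, $u\circ q$ is a uniform limit on $V'$ of functions $\frac1m\max_i(\log|f_i|+\lambda_i)$. Taking maxima over the fibres of $q$, we find that $u$ is a uniform limit on $V$ of the functions $\frac1m\max_i(\log\rho_{f_i}+\lambda_i)$. Hence $u$ satisfies~\eqref{eq:submean} on $V$.
\end{proof}

\begin{lem}\label{lem:strata}
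Let $\Cs$ be a commutative Banach ring and let $g_1,\dots,g_n\in\Cs$ have no common zero. Set
\[\Sigma_i=\{y\in\Mc(\Cs)\mid g_1(y)=\dots=g_{i-1}(y)=0,\ g_i(y)\ne0\}.\]
Let $w\colon\Mc(\Cs)\to\R_+$ be a continuous function that vanishes on $\Gamma(\Cs)$. Assume that, for each $i$, $w$ is psh on every open subset of $\Mc(\Cs)$ contained in $\Sigma_i\cap\{w>0\}$. Then $w=0$.
\end{lem}
\begin{proof}
Assume that the open set $\Omega=\{w>0\}$ is not empty. Let $i$ be the first index such that $g_i$ does not vanish identically on $\Omega$, and choose $y\in\Omega$ with $g_i(y)\ne0$. The set $\Omega\cap\{g_i\ne0\}$ is open and contained in $\Sigma_i$. For $\eps>0$, the function $w+\eps\log|g_i|$ is psh on this set and equal to $-\infty$ on the rest of $\Omega$, so it is psh on $\Omega$.

The compact set $K=\{w\ge w(y)/2\}$ is contained in $\Omega$ and does not meet $\Gamma(\Cs)$, and $w=w(y)/2$ on $\partial K$. Theorem~\ref{thm:max} gives
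\[w(y)+\eps\log|g_i(y)|\le\tfrac12w(y)+\eps\log\|g_i\|.\]
This is absurd for $\eps$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
We may assume that $X=\Spec B$. Let $Z$ be a non-empty reduced closed subscheme of $X$ and $\eta$ one of its generic points. The fibre $\pi^{-1}(\eta)$ has a point whose residue field is finite over that of $\eta$. Spreading it out, we find a non-empty principal open subset $S$ of $Z$ and a finite free covering $S'\to S$, of positive rank, such that $S'\to X$ factors through $\pi$.

By noetherian induction, there are elements $g_1,\dots,g_n$ of $B$ without common zero such that each reduced subscheme
\[S_i=\{g_1=\dots=g_{i-1}=0,\ g_i\ne0\}\]
has such a covering. By Lemmas~\ref{lem:pullback} and~\ref{lem:finite}, the restriction of $u$ to $S_i^\an$ is psh where it is defined.

Let $V$ be a standard compact set contained in the domain of $u$. View $u$ as a metric on the trivial bundle over $\Spec\Bs_V$, and use the notation of Section~4 with $R=\Bs_V[T_0]$. Let $\psi\ge u$ be continuous. The function $w=\max(\hat u,0)$ is continuous on $\Mc(\Cs_\psi)$ and vanishes on $D_\psi$, hence on $\Gamma(\Cs_\psi)$. On an open subset of $\{w>0\}$ lying over $S_i^\an$, it is equal to $u\circ p+\log|T_0|$, which is psh by Lemma~\ref{lem:pullback}. Lemma~\ref{lem:strata} shows that $\hat u\le0$ on $\widehat D_\psi$.

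By Proposition~\ref{prop:hull}, $u$ is a uniform limit on $V$ of elements of $\Fs(V)$. It therefore satisfies~\eqref{eq:submean} on $V$, and is psh.
\end{proof}

\begin{cor}
Assume that $\As$ is noetherian. Let $\pi\colon X'\to X$ be a surjective morphism of projective $\As$-schemes, $L$ an ample line bundle on $X$ and $\phi$ a continuous metric on $L$. If $\pi^*\phi$ is a uniform limit of Fubini--Study metrics on $\pi^*L$, then $\phi$ is a uniform limit of Fubini--Study metrics on $L$.
\end{cor}
\begin{proof}
The weights of $\pi^*\phi$ are psh by Corollary~\ref{cor:limits}. Those of $\phi$ are then psh by Theorem~\ref{thm:descent}, and Theorem~\ref{thm:global} applies.
\end{proof}

\begin{rem}
Over a non-archimedean field, one may also test subharmonicity only along analytic curves, as in~\cite{GR25}. Our arguments do not show that the functions obtained in this way are psh in the sense of Definition~\ref{def:psh}.
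\end{rem}

\end{document}
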